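\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Cu}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mv}{m_{\mathrm{MV}}}

\begin{document}

\title[Distribution of orbits of laminations]{Distribution of mapping class group orbits in the space of measured laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic distribution of every dense orbit of the mapping class group of a closed surface in the space of measured laminations. For almost every lamination, the orbital sums oscillate along with a Teichm\"uller geodesic, and their logarithmic averages converge. The main tool is a form of Mirzakhani's counting theorem which is uniform in the geodesic current.
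\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem and state of the art}

Let $S$ be a closed oriented surface of genus at least $2$, let $\Gamma$ be its mapping class group, and put $d=3\,\mathrm{genus}(S)-3$. The group $\Gamma$ acts on the space $\ML$ of measured laminations, a cone of dimension $2d$, and preserves the Thurston measure $\mu$. For the torus, the corresponding action is that of $\SL(2,\Z)$ on $\R^2/\pm$. In that case Ledrappier \cite{Le} and Nogueira \cite{No} found the distribution of every dense orbit: if $u$ has irrational slope, then
\begin{equation}\label{torus}
\lim_{T\to\infty}\frac1T\sum_{g\in \SL(2,\Z),\ \|g\|\le T}f(gu)=c\int_{\R^2}\frac{f(v)}{|u|\,|v|}\,dv .
\end{equation}
Ledrappier's proof rests on the equidistribution of non-closed horocycles, due to Dani and Smillie \cite{DS}.

In higher genus, Masur \cite{Ma2} proved that $\mu$ is ergodic. Lindenstrauss and Mirzakhani \cite{LM} and Hamenst\"adt \cite{Ha} classified the invariant Radon measures, and the orbit closures are described in \cite{LM}. An orbit is dense exactly when the lamination has no closed leaf. The discrete orbits were counted by Mirzakhani \cite{Mi1}. Her theorem was extended to arbitrary curves and to filling currents \cite{Mi2,RS,ES}, and there are versions with error terms \cite{EMM,AH}. The counterpart of \eqref{torus} is missing from this picture: we know of no asymptotic formula for any non-discrete orbit in $\ML$.

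We prove such a formula for every dense orbit, and show that \eqref{torus} does not carry over. The guiding idea comes from Maucourant and Schapira \cite{MS}, who studied Fuchsian groups of infinite covolume acting on $\R^2$. They normalize orbital sums by the mass of a horocyclic ball, and write this mass as a power of the radius times a function $\tau$ evaluated along a geodesic. The variations of $\tau$ rule out a limit, while the ergodic theorem gives a limit in logarithmic average. We find the same mechanism for $\Gamma$, although moduli space has finite volume.

\subsection{Equidistribution of small currents}

Let $\Cu\supset\ML$ be the space of geodesic currents, with its intersection form $i$. Fix a hyperbolic metric on $S$, and let $\ell$ be the associated length function on $\Cu$. A current is \emph{filling} if it has positive intersection with every nonzero current. We set
$$
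B(\xi)=\mu\{\eta\in\ML:\ i(\eta,\xi)\le 1\}.
$$
The following theorem plays the part of the theorem of Dani and Smillie.

\begin{thm}\label{small}
There is a constant $\kappa>0$, depending only on $S$, with the following property. For every sequence of filling currents $\xi_n$ such that $\ell(\xi_n)\to0$, and every $f\in C_c(\Cu)$,
$$
\lim_{n\to\infty}\frac1{B(\xi_n)}\sum_{g\in\Gamma}f(g\xi_n)=\kappa\int_{\ML}f\,d\mu .
$$
\end{thm}

The case $\xi_n=\xi/n$ is the known one \cite{Mi2,RS,ES}. Here $\xi_n/\ell(\xi_n)$ may degenerate in any way and at any speed. Nothing changes if $\xi_n$ is replaced by a translate, so it is enough to assume that $\inf_g\ell(g\xi_n)\to0$.

One consequence is that Mirzakhani's asymptotic holds uniformly over moduli space. For a hyperbolic metric $Y$, write $B(Y)$ for the value of $B$ on its Liouville current, and $\sys Y$ for its systole.

\begin{cor}\label{uniform}
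Let $\gamma$ be an integral simple multicurve or a filling closed curve. The number of elements of $\Gamma\gamma$ of $Y$-length at most $L$ is
$$
(1+o(1))\,c(\gamma)B(Y)L^{2d}\qquad\text{as}\qquad \frac{L}{1+\log^+(1/\sys Y)}\to\infty,
$$
uniformly in $Y$, where $c(\gamma)>0$ depends only on $\gamma$.
\end{cor}

The logarithmic scale cannot be lowered. By the collar lemma, a filling curve has length at least $2\log(1/\sys Y)-O(1)$.

\subsection{Orbit distribution on $\ML$}

Fix a filling current $\sigma$, for instance a filling closed curve, and consider the finite sets
$$
\Gamma_T=\{g\in\Gamma:\ \ell(g\sigma)\le T\}.
$$
For a lamination $\lambda$, define
$$
V(T)=\mu\{\eta\in\ML:\ i(\eta,\lambda)\le1,\ \ i(\eta,\sigma)\le T\,i(\eta,\lambda)\}.
$$
This is the cone measure of the part of the horosphere $\{i(\cdot,\lambda)=1\}$ on which $i(\cdot,\sigma)\le T$.

\begin{thm}\label{main}
Let $\lambda\in\ML\setminus\{0\}$ have no closed leaf. Then $V(T)\to\infty$, the ratio $V(2T)/V(T)$ is bounded for large $T$, and for every $f\in C_c(\ML\setminus\{0\})$,
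$$
\sum_{g\in\Gamma_T}f(g\lambda)=\kappa\int_{\ML}f(v)\,V\Big(\frac{T}{\ell(v)}\Big)\,d\mu(v)+o(V(T)).
$$
\end{thm}

If $f\ge0$ is nonzero, the main term is comparable to $V(T)$. The lamination need not be minimal or uniquely ergodic, and no Diophantine condition is imposed.

To describe $V$, we use the Teichm\"uller flow. Let $\Q$ be the quotient by $\Gamma$ of the set of jointly filling pairs $(\alpha,\alpha')\in\ML^2$ with $i(\alpha,\alpha')=1$. This is the moduli space of quadratic differentials of area one. It carries the flow $a_t(\alpha,\alpha')=(e^{t/2}\alpha,e^{-t/2}\alpha')$ and the Masur--Veech probability measure $\mv$. Put
$$
\tau(\alpha,\alpha')=\mu\{\eta\in\ML:\ i(\eta,\alpha')\le i(\eta,\alpha)\le1\},
\qquad v\star\lambda=\ell(v)\,i(\lambda,\sigma).
$$

\begin{thm}\label{flow}
Let $\lambda$ be minimal, filling and uniquely ergodic, and let $q=(\lambda,\lambda')\in\Q$. For every $f\in C_c(\ML\setminus\{0\})$,
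$$
\frac1{T^d}\sum_{g\in\Gamma_T}f(g\lambda)=\kappa\int_{\ML}\frac{f(v)}{(v\star\lambda)^d}\,
\tau\big(a_{\log (T/(v\star\lambda))}q\big)\,d\mu(v)+o\big(\tau(a_{\log T}q)\big).
$$
\end{thm}

For the torus, $\tau$ is constant, because $\SL(2,\R)$ acts transitively on the pairs, and the formula takes the shape of \eqref{torus}. In higher genus $\tau$ is unbounded, and even ratios of orbital sums fail to converge.

\begin{prop}\label{nolimit}
Let $f\in C_c(\ML\setminus\{0\})$ be nonnegative and nonzero, and let $r>1$. For $\mu$-almost every $\lambda$, the quantity $T^{-d}\sum_{g\in\Gamma_T}f(g\lambda)$ has finite lower limit and infinite upper limit, and
$$
\frac{\sum_{g\in\Gamma_T}f(r\,g\lambda)}{\sum_{g\in\Gamma_T}f(g\lambda)}
$$
has no limit as $T\to\infty$.
\end{prop}

The analogue of \eqref{torus} holds after averaging over scales.

\begin{thm}\label{cesaro}
For $\mu$-almost every $\lambda$ and every $f\in C_c(\ML\setminus\{0\})$,
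$$
\lim_{R\to\infty}\frac1{\log R}\int_1^R\frac1{T^d}\sum_{g\in\Gamma_T}f(g\lambda)\,\frac{dT}T
=\kappa\int_{\Q}\tau\,d\mv\int_{\ML}\frac{f(v)}{(v\star\lambda)^d}\,d\mu(v).
$$
\end{thm}

In \cite{MS}, the integrability of $\tau$ depends on the group. Here it always holds.

\begin{thm}\label{integrable}
The function $\tau$ belongs to $L^1(\Q,\mv)$.
\end{thm}

\subsection{Other orbits and earlier methods}

We do not treat surfaces with punctures, nor laminations with a closed leaf, whose orbits are not dense.

Two features of the proof of Theorem \ref{small} go back to \cite{Mi1}: one passes to an invariant limit measure, and one identifies it by comparison with the set of all integral multicurves. The use of currents and of the classification of invariant measures in such counts is developed in \cite{ES}. Our task is to control the limit when the currents degenerate. We do this by counting inside cosets of groups of Dehn twists.

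Section \ref{prelim} collects standard facts. Theorem \ref{small} and Corollary \ref{uniform} are proved in Section \ref{secsmall}, and Theorems \ref{main} and \ref{flow} in Section \ref{secorbits}. Section \ref{sectau} studies $\tau$ and contains the remaining proofs.

\section{Preliminaries}\label{prelim}

The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on the fixed metric and on finitely many fixed curves.

\subsection{Currents and laminations}

We refer to \cite{Bo}. The form $i$ is continuous, symmetric, bilinear and $\Gamma$-invariant. Weighted closed curves are dense in $\Cu$, and $\ML=\{\xi:i(\xi,\xi)=0\}$. The sets $\{\ell\le L\}$ are compact. Hence $i(\xi,\xi')\le C\ell(\xi)\ell(\xi')$, the filling currents form an open set, and $i(\xi,\cdot)$ is comparable to $\ell$ when $\xi$ is filling, locally uniformly in $\xi$.

Fix a finite filling union $\omega$ of simple closed geodesics. For each $L$, only finitely many $g\in\Gamma$ satisfy $\ell(g\omega)\le L$. It follows that $\Gamma$ acts properly discontinuously on the filling currents.

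\subsection{Coordinates and resolution of crossings}

We refer to \cite{PH}. A pants decomposition $\{\beta_1,\dots,\beta_d\}$ gives Dehn--Thurston coordinates $m_k(\eta)=i(\eta,\beta_k)$ and $t_k(\eta)$. The open set where all $m_k$ are positive has full measure, and there $\mu$ is a multiple of Lebesgue measure. The Dehn twist $D_{\beta_k}$ adds $m_k$ to $t_k$ and fixes the other coordinates.

The standard train tracks divide $\ML$ into finitely many convex polyhedral cones of dimension $2d$ with disjoint interiors. In each cone, the set $\ML(\Z)$ of integral multicurves consists of the points of a lattice, and $\mu$ is the Lebesgue measure for which this lattice has covolume one. In particular $\mu(sE)=s^{2d}\mu(E)$.

Suppose that a multicurve $\eta''$ is obtained by resolving the crossings of two multicurves $\eta,\eta'$ in minimal position. Then $i(\eta'',\xi)\le i(\eta,\xi)+i(\eta',\xi)$ for every current $\xi$. When $\xi$ is a closed curve, this is seen on geodesic representatives, and the general case follows by density. We need two consequences, which extend from multicurves to laminations by homogeneity and continuity.

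First, in each train track cone, as in \cite[Appendix A]{Mi1},
\begin{equation}\label{subadd}
i(\eta+\eta',\xi)\le i(\eta,\xi)+i(\eta',\xi),
\end{equation}
where the sum is the sum of weights.

Second, let $\beta=\beta_k$, and let $\tw^s$ be the $\mu$-preserving flow on $\{m_k>0\}$ that adds $s$ to $t_k$. Then
\begin{equation}\label{luo}
\begin{aligned}
i(\tw^s\eta,\xi)&\le i(\eta,\xi)+|s|\,i(\beta,\xi),\\
|s|\,i(\beta,\xi)&\le i(\eta,\xi)+i(\tw^s\eta,\xi).
\end{aligned}
\end{equation}
Indeed, for integral $\eta$ and $s$, the multicurve $\tw^s\eta$ is a resolution of $\eta$ and $|s|\beta$. By Luo's cancellation law \cite{Lu}, a resolution of $\eta$ and $\tw^s\eta$ contains $|s|\beta$.

We also use the bound, valid for every current $\xi$ and $n\in\Z$,
\begin{equation}\label{dehn}
\ell(D_\beta^n\xi)\le\ell(\xi)+|n|\,\ell(\beta)\,i(\beta,\xi).
\end{equation}

\subsection{Winding numbers}

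Let $\beta=\beta_k$ be a curve of a fixed pants decomposition, with its standard embedded collar. A geodesic arc crossing the collar has a \emph{winding number}: the signed length of its projection to $\beta$, divided by $\ell(\beta)$. We use two standard facts; see \cite[Section 3]{Min}. Two arcs with winding numbers $x$ and $y$ meet at least $|x-y|-C$ times in the collar. All crossing arcs of a lamination $\eta$ have winding number $t_k(\eta)/m_k(\eta)+O(1)$. Therefore, for $\eta,\eta'\in\ML$,
\begin{equation}\label{det}
i(\eta,\eta')\ge|t_k(\eta)m_k(\eta')-t_k(\eta')m_k(\eta)|-Cm_k(\eta)m_k(\eta').
\end{equation}

For $g\in\Gamma$, choose an arc of the geodesic system $g\omega$ crossing the collar, and let $w_\beta(g)$ be its winding number. The self-intersection number of $g\omega$ does not depend on $g$, so another choice changes $w_\beta(g)$ by $O(1)$. We have
\begin{equation}\label{equiv}
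w_{\beta_k}(D_{\beta_1}^{n_1}\cdots D_{\beta_d}^{n_d}g)=w_{\beta_k}(g)+n_k+O(1).
\end{equation}
Any arc crossing the collar meets the chosen arcs of $\omega$ and $g\omega$ at least $|w_\beta(g)|-C$ times in total. Integrating against the current $g\xi$ gives
\begin{equation}\label{wind}
\big(|w_\beta(g)|-C\big)\,i(\beta,g\xi)\le i(g\omega,g\xi)+i(\omega,g\xi)\le C\big(\ell(\xi)+\ell(g\xi)\big).
\end{equation}

\subsection{The Thurston and Masur--Veech measures}\label{measures}

The measure $\mu$ has full support and is $\Gamma$-ergodic \cite{Ma2}. Almost every lamination is minimal, filling and uniquely ergodic \cite{Ma1,Ve1}. The measure $\mv$ is the normalized cone measure induced by $\mu\otimes\mu$, and the flow $(a_t)$ preserves it and is mixing \cite{Ma1,Ve2}. By Fubini's theorem, if a flow-invariant subset of $\Q$ has full measure, then $\mu$-almost every $\lambda$ is the first coordinate of one of its points.

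For a subsurface $\Sigma$, let $\ML(\Sigma)$ be the space of measured laminations supported in its interior. Its Thurston measure is homogeneous of degree $\dim\ML(\Sigma)$. If $\Sigma$ is empty, this measure is the Dirac mass at $0$.

\begin{thm}[\cite{LM}; see also \cite{Ha}]\label{classif}
Let $\nu$ be a locally finite $\Gamma$-invariant ergodic measure on $\ML\setminus\{0\}$ which is not a multiple of $\mu$. Then there are $j\ge1$ distinct disjoint simple closed curves $\gamma_1,\dots,\gamma_j$, weights $c_k>0$, and a possibly empty union $\Sigma$ of components of $S\setminus\bigcup\gamma_k$, with the following property. The measure $\nu$ is a multiple of the sum of the distinct $\Gamma$-translates of the image of the Thurston measure of $\ML(\Sigma)$ under $\eta\mapsto\eta+\sum c_k\gamma_k$.
\end{thm}

In this situation $\dim\ML(\Sigma)\le2d-2j$.

\section{Equidistribution of small currents}\label{secsmall}

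\subsection{Counting integral multicurves}

\begin{lem}\label{lattice}
For every filling current $\xi$ and every $L>0$, the number of $\eta\in\ML(\Z)$ with $i(\eta,\xi)\le L$ lies between
$$
B(\xi)\big(L-C\ell(\xi)\big)_+^{2d}\qquad\text{and}\qquad B(\xi)\big(L+C\ell(\xi)\big)^{2d}.
$$
\end{lem}

\begin{proof}
In each train track cone, choose a bounded fundamental domain $E$ for the lattice, contained in the interior of the cone. By \eqref{subadd}, adding a point of $E$ increases $i(\cdot,\xi)$ by at most $C\ell(\xi)$.

As $\eta$ ranges over the lattice points of the cone with $i(\eta,\xi)\le L$, the sets $\eta+E$ are disjoint, have measure one, and lie in $\{i(\cdot,\xi)\le L+C\ell(\xi)\}$. Summing over the cones and using homogeneity gives the upper bound.

Conversely, let $x$ be a point of the cone with $i(x,\xi)\le L-C\ell(\xi)$. Then $x+E$ contains a lattice point $\eta$. It is interior to the cone and satisfies $i(\eta,\xi)\le L$. The points $x$ leading to a given $\eta$ lie in $\eta-E$, which has measure one. This gives the lower bound.
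\end{proof}

\subsection{Two lemmas on mapping classes}

\begin{lem}\label{upper}
For every filling current $\xi$ and every $L>0$,
$$
\#\{g\in\Gamma:\ \ell(g\xi)\le L\}\le C\,B(\xi)\big(L+\ell(\xi)\big)^{2d}.
$$
\end{lem}

\begin{proof}
Fix two pants decompositions $P_1,P_2$ such that every curve of $P_1$ crosses every curve of $P_2$. For instance, take for $P_2$ the image of $P_1$ under a high power of a pseudo-Anosov class.

For every $g$ there is $j\in\{1,2\}$ such that $|w_\beta(g)|\le C$ for all $\beta\in P_j$. This is a case of Behrstock's inequality \cite{Be}. Indeed, if $|w_\alpha(g)|$ is large for some $\alpha\in P_1$, then a segment of $g\omega$ follows $\alpha$ closely for several turns. It crosses each $\beta\in P_2$ at an angle bounded from below, hence with bounded winding number.

Assign to $g$ the index $j$ and the multicurve $g^{-1}P_j$. The twists along $P_j$ generate a subgroup of finite index in the stabilizer of $P_j$. So, by \eqref{equiv}, this assignment has fibres of bounded size. If $\ell(g\xi)\le L$, then $i(g^{-1}P_j,\xi)=i(P_j,g\xi)\le CL$. Lemma \ref{lattice} now applies.
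\end{proof}

\begin{lem}\label{extend}
Let $\gamma$ be a nonempty union of distinct disjoint simple closed curves, with stabilizer $\Gamma_\gamma$. For every $g\in\Gamma$ there is $s\in\Gamma_\gamma$ such that, for all currents $\xi$,
$$
\ell(sg\xi)\le C\big(\ell(\xi)+i(\gamma,g\xi)\big).
$$
The constant does not depend on $g$.
\end{lem}

\begin{proof}
The geodesic graph $G=\gamma\cup g\omega$ cuts $S$ into discs. Delete, one at a time, edges outside $\gamma$ that separate two different faces, and then pendant edges. We obtain a graph $G'\supset\gamma$ whose faces are discs, with exactly one face in each component of $S\setminus\gamma$. Once vertices of valence two are ignored, Euler's formula bounds the number of edges of $G'$. So some $s\in\Gamma_\gamma$ carries $G'$ to one of finitely many model graphs.

The curves of $\omega$ can be homotoped into each model graph. Hence $s^{-1}\omega$ is homotopic to a family of paths in $G'$ that cover each edge at most $C$ times. If $\xi$ is a closed curve, counting the crossings of $g\xi$ with $G$ gives
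$$
i(\omega,sg\xi)=i(s^{-1}\omega,g\xi)\le C\big(i(\omega,\xi)+i(\gamma,g\xi)\big).
$$
This extends to all currents by density. Finally, $i(\omega,\cdot)$ is comparable to $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{small}}

Put
$$
\nu_n=\frac1{B(\xi_n)}\sum_{g\in\Gamma}\delta_{g\xi_n}.
$$
Note that $B(\xi_n)\ge c\,\ell(\xi_n)^{-2d}\to\infty$.

\medskip
$*$ \emph{First step: limit measures.}
By Lemma \ref{upper}, the measures $\nu_n$ are uniformly bounded on compact sets. Pass to a subsequence converging vaguely to a measure $\nu$. It is enough to show that $\nu=\kappa\mu$, with $\kappa$ independent of the sequence.

The measure $\nu$ is $\Gamma$-invariant. It is supported on $\ML$, because $i(g\xi_n,g\xi_n)=i(\xi_n,\xi_n)\to0$. Lemma \ref{upper} also gives
\begin{equation}\label{growth}
\nu\{\ell\le L\}\le CL^{2d}\qquad\text{for all }L>0 .
\end{equation}
In particular $\nu(\{0\})=0$.

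\medskip
$*$ \emph{Second step: $\nu$ is a multiple of $\mu$.}
Suppose not, and apply Theorem \ref{classif} to the ergodic components of $\nu$. We find curves $\gamma_1,\dots,\gamma_j$ with $j\ge1$, a subsurface $\Sigma$, and $b>0$, such that the compact sets
$$
K_L=\Big\{\eta+\sum c_k\gamma_k:\ \eta\in\ML(\Sigma),\ \ell(\eta)\le L,\ 0\le c_k\le b\Big\}
$$
satisfy
\begin{equation}\label{lowerK}
\nu(K_L)\ge cL^{2d-2j}\qquad\text{for }0<L\le1 .
\end{equation}
All constants in this step are independent of $L$.

Let $H\simeq\Z^j$ be generated by the twists $D_{\gamma_k}$. Let $O$ be an open neighbourhood of $K_L$ on which $\ell\le C$ and $i(\gamma_k,\cdot)\le1$ for all $k$. Suppose that $g\xi_n\in O$, and put $e_k=i(\gamma_k,g\xi_n)$. These numbers are positive and depend only on the coset $Hg$. By \eqref{wind}, $|w_{\gamma_k}(g)|\le C/e_k$. By \eqref{equiv}, it follows that
\begin{equation}\label{coset1}
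\#\{g_1\in Hg:\ g_1\xi_n\in O\}\le C\prod_ke_k^{-1}.
\end{equation}

Now untwist $g$, by setting
$$
g'=\prod_kD_{\gamma_k}^{-\lfloor w_{\gamma_k}(g)\rfloor}\,g .
$$
Then $|w_{\gamma_k}(g')|\le C$, and $\ell(g'\xi_n)\le C$ by \eqref{dehn}. We claim that, if $O$ is small enough and $n$ is large enough, then
\begin{equation}\label{untwisted}
\ell(g'\xi_n)\le2L .
\end{equation}

Otherwise there are elements $g_n$ such that, along a subsequence,
$$
g_n\xi_n\to\eta+\sum c_k\gamma_k\in K_L,\qquad g_n'\xi_n\to\zeta,\qquad \ell(\zeta)\ge2L .
$$
The current $\zeta$ is a lamination. The group $H$ fixes every curve that does not cross any $\gamma_k$, so the two limits have the same intersection number with every such curve. Hence $\zeta=\eta+\sum c_k'\gamma_k$ for some $c_k'\ge0$.

Suppose that $c'_k>0$. The system $g_n'\omega$ contains an arc crossing the collar of $\gamma_k$ with bounded winding number. Lift these arcs so that they meet a fixed compact part of a lift $\tilde\gamma_k$. They cross it at angles bounded from below, so they cross all geodesics in a fixed neighbourhood of $\tilde\gamma_k$. For large $n$, this neighbourhood has mass at least $c_k'/2$ for $g_n'\xi_n$. Thus
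$$
c_k'/2\le i(g_n'\omega,g_n'\xi_n)=i(\omega,\xi_n)\to0,
$$
which is absurd. So $\zeta=\eta$ and $\ell(\zeta)\le L$. This contradiction proves \eqref{untwisted}.

By \eqref{untwisted} and \eqref{dehn}, all the elements $g_1=\prod D_{\gamma_k}^{p_k}g'$ with $0\le p_k\le L/e_k$ satisfy $\ell(g_1\xi_n)\le CL$. Therefore
\begin{equation}\label{coset2}
\#\{g_1\in Hg:\ \ell(g_1\xi_n)\le CL\}\ge L^j\prod_ke_k^{-1}.
\end{equation}
Compare \eqref{coset1} with \eqref{coset2} and sum over the cosets. This gives $\nu_n\{\ell\le CL\}\ge cL^j\nu_n(O)$ for large $n$. In the limit, \eqref{lowerK} yields
$$
\nu\{\ell\le CL\}\ge cL^j\nu(K_L)\ge cL^{2d-j}.
$$
For small $L$ this contradicts \eqref{growth}. Hence $\nu=\kappa'\mu$ for some $\kappa'\ge0$.

\medskip
$*$ \emph{Third step: the constant.}
We write the number of integral multicurves as an orbital sum. Up to $\Gamma$, a nonzero multicurve has finitely many possible supports $\gamma=\gamma_1\cup\dots\cup\gamma_j$. Choose one of each type, and put
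$$
n_\gamma(\zeta)=\#\Big\{p\in\Z_{\ge1}^j:\ \sum_kp_k\,i(\gamma_k,\zeta)\le1\Big\}.
$$
This function is $\Gamma_\gamma$-invariant, and
\begin{equation}\label{unfold}
\#\{\eta\in\ML(\Z)\setminus\{0\}:\ i(\eta,\xi_n)\le1\}=\sum_\gamma\ \sum_{g\in\Gamma_\gamma\backslash\Gamma}n_\gamma(g\xi_n).
\end{equation}

Take $\chi\in C_c(\Cu)$ with $0\le\chi\le1$ and $\chi=1$ on $\{\ell\le C_1\}$, where $C_1$ is chosen below. Let $U_\gamma$ be the open set of currents $\zeta$ such that $\zeta+\gamma$ is filling. On $U_\gamma$, the function $n_\gamma$ is finite. By proper discontinuity, the sum
$$
\chi_\gamma(\zeta)=\sum_{s\in\Gamma_\gamma}\chi(s\zeta)
$$
is locally finite on $U_\gamma$, hence continuous there. Define
$$
F_\gamma=\frac{n_\gamma\,\chi}{\max(\chi_\gamma,n_\gamma,1)}\ \text{ on }U_\gamma,\qquad F_\gamma=0\ \text{ elsewhere}.
$$
This function takes values in $[0,1]$ and has compact support.

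It is also continuous at $\mu$-almost every point. Indeed, a geodesic which does not cross a minimal filling lamination is asymptotic to one of its leaves, so it crosses $\gamma$. Thus $U_\gamma$ has full measure. The discontinuities of $n_\gamma$ in $U_\gamma$ lie in countably many level sets of homogeneous functions, and these are null.

Suppose that $\ell(\xi_n)\le1$, and that $\zeta=g\xi_n$ has $n_\gamma(\zeta)>0$. Then $i(\gamma,\zeta)\le1$. Lemma \ref{extend} gives $s\in\Gamma_\gamma$ with $\ell(s\zeta)\le C$. For each vector $p$ counted by $n_\gamma(s\zeta)$, inequality \eqref{dehn} gives
$$
\ell\Big(\prod_kD_{\gamma_k}^{p_k}\,s\zeta\Big)\le C+\max_k\ell(\gamma_k).
$$
Choose $C_1$ larger than the right-hand side for all the chosen $\gamma$. Then $\chi_\gamma(\zeta)\ge n_\gamma(\zeta)\ge1$. It follows that $\sum_{s\in\Gamma_\gamma}F_\gamma(s\zeta)=n_\gamma(\zeta)$ at every point $\zeta\in\Gamma\xi_n$.

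Put $F=\sum_\gamma F_\gamma$. The right-hand side of \eqref{unfold} equals $B(\xi_n)\nu_n(F)$. By Lemma \ref{lattice}, the left-hand side is equivalent to $B(\xi_n)$. Hence $1=\lim\nu_n(F)=\kappa'\mu(F)$. So $\kappa'=1/\mu(F)$ is positive and does not depend on the sequence. \qed

\subsection{Proof of Corollary \ref{uniform}}

Let $\xi$ be the Liouville current of $Y$ divided by $L$, so that $B(\xi)=B(Y)L^{2d}$. Choose a Bers pants decomposition of $Y$ and reduce its twist parameters. The usual estimates for right-angled hexagons \cite{Bu} show that some translate of $\omega$ has $Y$-length at most $C(1+\log^+(1/\sys Y))$. So $\inf_g\ell(g\xi)\to0$ in the stated range, and Theorem \ref{small} applies along any sequence in that range.

If $\gamma$ is filling, its stabilizer is finite. We apply the theorem to the indicator function of $\{i(\cdot,\gamma)\le1\}$, a compact set with null boundary. If $\gamma$ is an integral simple multicurve, we repeat the third step for its support. In the numerator of $F_\gamma$, we count only the weight vectors $p$ which give a multicurve of the prescribed type. In both cases the count divided by $B(\xi)$ has a limit depending only on $\gamma$. The limit is positive, since for fixed $Y$ it is Mirzakhani's constant \cite{Mi1,Mi2}. \qed

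\section{From laminations to currents}\label{secorbits}

In this section $\lambda\ne0$ has no closed leaf. We encode both $\lambda$ and the condition $g\in\Gamma_T$ in the filling current
$$
\xi_T=\lambda+\sigma/T,\qquad\text{and we write }B_T=B(\xi_T).
$$

\subsection{The volume $V$}

\begin{lem}\label{shrink}
For every $p>0$, we have $\inf_g\ell\big(g(p\lambda+\sigma/T)\big)\to0$ as $T\to\infty$. In particular $B_T\to\infty$.
\end{lem}

\begin{proof}
The transverse measure of $\lambda$ has no atom. In each minimal component, choose a transverse arc of positive measure less than $\varepsilon$. The first return map divides $\lambda$ into a bounded number of bands. So $\lambda$ is carried by a train track with boundedly many branches, all of weight less than $\varepsilon$. There are finitely many such tracks up to $\Gamma$. Hence $\ell(g\lambda)\le C\varepsilon$ for some $g$. For this $g$, we have $\ell(g\sigma)/T\to0$.
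\end{proof}

\begin{lem}\label{volume}
The set $\{\eta\in\ML:i(\eta,\lambda)=0\}$ is null. For large $T$, the ratio $V(T)/B_T$ lies between two positive constants, and $V(2T)\le CV(T)$.
\end{lem}

\begin{proof}
Let $W(T)=\mu\{i(\cdot,\lambda)\le1,\ i(\cdot,\sigma)\le T\}$. Clearly $V(T)\le W(T)$. By homogeneity,
$$
B_T\le W(T)\le4^dB_T,\qquad W(rT)\le r^{2d}W(T)\quad(r\ge1).
$$

Choose a simple closed curve $\beta$ with $b=i(\beta,\lambda)>0$, and let $\tw^s$ be the twist flow along $\beta$. For $0<\varepsilon\le1$, put
$$
E=\{\eta:\ i(\eta,\beta)>0,\ i(\eta,\lambda)\le\varepsilon,\ i(\eta,\sigma)\le T\}.
$$
Consider the sets $\tw^{3k\varepsilon/b}E$, for integers $0\le k\le1/(3\varepsilon)$. By the second inequality in \eqref{luo}, they are pairwise disjoint. By the first, they lie in $\{i(\cdot,\lambda)\le2,\ i(\cdot,\sigma)\le2T\}$ as soon as $T\ge i(\beta,\sigma)/b$. Therefore
$$
\mu(E)\le3\cdot4^d\,\varepsilon\,W(T).
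$$
Letting $\varepsilon\to0$ proves the first assertion.

Now take $\varepsilon=1/(6\cdot4^d)$. Then at least half of the set defining $W(T)$ satisfies $i(\eta,\lambda)>\varepsilon$. Hence
$$
V(T/\varepsilon)\ge\tfrac12W(T)\ge\tfrac12\varepsilon^{2d}\,W(T/\varepsilon).
$$
The other assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The statements about $V$ follow from Lemmas \ref{shrink} and \ref{volume}. Consider the $\Gamma$-invariant measures
$$
\rho_T=\frac1{B_T}\sum_{g\in\Gamma}\delta_{(g\lambda,\ g\sigma/T)}\qquad\text{on }\ML\times\Cu .
$$
Let $\theta_T$ be the law of $x=i(\eta,\lambda)/i(\eta,\xi_T)\in[0,1]$, when $\eta$ is distributed according to $\mu/B_T$ on $\{i(\cdot,\xi_T)\le1\}$. By polar integration, for $p>0$ and $s>0$,
\begin{align}
B(p\lambda+\sigma/T)&=B_T\int(px+1-x)^{-2d}\,d\theta_T(x),\label{polar1}\\
V(sT)&=B_T\int_{\{1-x\le sx\}}x^{-2d}\,d\theta_T(x).\label{polar2}
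\end{align}

For $p>0$, the map $\pi_p(\zeta_1,\zeta_2)=p\zeta_1+\zeta_2$ is proper. By Theorem \ref{small} and Lemma \ref{shrink}, $(\pi_1)_*\rho_T\to\kappa\mu$. So every sequence $T_n\to\infty$ has a subsequence along which $\rho_{T_n}\to\rho$ and $\theta_{T_n}\to\theta$, with $(\pi_1)_*\rho=\kappa\mu$. We now identify $\rho$.

If $\zeta_1+\zeta_2=\zeta$ is a uniquely ergodic lamination, then $(\zeta_1,\zeta_2)=(x\zeta,(1-x)\zeta)$ for some $x\in[0,1]$. So we may view $\rho$ as a measure in the variables $(\zeta,x)$, and $\Gamma$ does not move $x$. Restrict $x$ to a Borel subset of $[0,1]$ and project to the variable $\zeta$. The resulting measure is invariant and bounded by $\kappa\mu$, so by ergodicity it is a multiple of $\mu$. Thus $\rho=\kappa\,\mu\otimes\theta'$ for a probability measure $\theta'$ on $[0,1]$. Consequently,
$$
(\pi_p)_*\rho=\kappa\Big(\int(px+1-x)^{-2d}\,d\theta'(x)\Big)\mu .
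$$
On the other hand, apply Theorem \ref{small} to $p\lambda+\sigma/T_n$. By \eqref{polar1}, it gives the same formula with $\theta$ in place of $\theta'$. Differentiating at $p=1$ shows that $\theta$ and $\theta'$ have the same moments. Hence $\theta'=\theta$.

Let $\Phi(\zeta_1,\zeta_2)=f(\zeta_1)\mathbf 1_{\{\ell(\zeta_2)\le1\}}$, so that $\sum_{g\in\Gamma_T}f(g\lambda)=B_T\,\rho_T(\Phi)$. The function $\Phi$ is bounded, has compact support, and is continuous $\rho$-almost everywhere. By dominated convergence,
$$
G(x)=\int_{\ML}\Phi(x\zeta,(1-x)\zeta)\,d\mu(\zeta)
$$
is continuous on $[0,1]$. So $\rho_{T_n}(\Phi)$ and $\kappa\,\theta_{T_n}(G)$ have the same limit $\kappa\,\theta(G)$. Since the initial sequence was arbitrary,
$$
\sum_{g\in\Gamma_T}f(g\lambda)=\kappa B_T\,\theta_T(G)+o(B_T).
$$

We have $G(0)=0$. For $x>0$, the change of variable $v=x\zeta$ gives
$$
G(x)=x^{-2d}\int f(v)\,\mathbf 1_{\{(1-x)\ell(v)\le x\}}\,d\mu(v).
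$$
By Fubini's theorem and \eqref{polar2},
$$
B_T\,\theta_T(G)=\int f(v)\,V(T/\ell(v))\,d\mu(v).
$$
Finally, $o(B_T)=o(V(T))$ by Lemma \ref{volume}. \qed

\subsection{Proof of Theorem \ref{flow}}

Let $V'$ be defined like $V$, with $\lambda'$ in place of $\sigma$. Replacing $\eta$ by $T^{-1/2}\eta$ in the definition of $\tau$ gives
\begin{equation}\label{renorm}
V'(T)=T^d\,\tau(a_{\log T}q).
\end{equation}

The only laminations having zero intersection with $\lambda$ are its multiples. Hence, if $i(\eta,\lambda)\le1$ and $\ell(\eta)\to\infty$, the projective class of $\eta$ tends to that of $\lambda$. In that case $i(\eta,\sigma)/i(\eta,\lambda')$ tends to $b=i(\lambda,\sigma)$. For every $\varepsilon>0$, there is therefore a constant $C_\varepsilon$ such that
$$
V'(e^{-\varepsilon}T/b)-C_\varepsilon\le V(T)\le V'(e^{\varepsilon}T/b)+C_\varepsilon\qquad\text{for all }T>0 .
$$
In particular, $V$ and $V'$ are comparable at infinity.

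We may assume that $f\ge0$. Insert these inequalities into Theorem \ref{main}, and change $v$ into $e^{\pm\varepsilon}v$. This replaces $f(v)$ by $e^{\pm2d\varepsilon}f(e^{\pm\varepsilon}v)$. As $\varepsilon\to0$, these functions converge uniformly to $f$, with supports in a fixed compact subset of $\ML\setminus\{0\}$. Since $V'(2T)\le CV'(T)$ for large $T$, we obtain
$$
\sum_{g\in\Gamma_T}f(g\lambda)=\kappa\int f(v)\,V'\Big(\frac T{v\star\lambda}\Big)\,d\mu(v)+o(V'(T)).
$$
We conclude by \eqref{renorm}. \qed

\section{The function $\tau$}\label{sectau}

The function $\tau$ is positive, since the set defining $\tau(\alpha,\alpha')$ contains a neighbourhood of $\alpha'/2$. The definitions also give
\begin{equation}\label{tauB}
\tau(\alpha,\alpha')\le4^dB(\alpha+\alpha'),\qquad B(\alpha+\alpha')\le\tau(\alpha,\alpha')+\tau(\alpha',\alpha).
\end{equation}

\subsection{Proof of Proposition \ref{nolimit}}

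\begin{lem}\label{unbounded}
The function $\tau$ is not essentially bounded for $\mv$.
\end{lem}

\begin{proof}
Let $\alpha_0,\alpha_0'$ be simple closed curves meeting once. As the genus is at least $2$, there is an essential simple closed curve $\beta$ disjoint from both. The open set $\{i(\cdot,\alpha_0+\alpha_0')<1\}$ is invariant under $D_\beta$. It contains a small box, in Dehn--Thurston coordinates, whose images under the powers of $D_\beta$ are disjoint. So it has infinite measure.

By Fatou's lemma, $B(\alpha+\alpha')\to\infty$ as $(\alpha,\alpha')\to(\alpha_0,\alpha_0')$. Since $\mu\otimes\mu$ has full support, $B(\alpha+\alpha')$ is not essentially bounded on $\Q$. The exchange of $\alpha$ and $\alpha'$ preserves $\mv$, and \eqref{tauB} finishes the proof.
\end{proof}

For $f$ as in the proposition, set
$$
\tau_f(q)=\int f(v)\,\ell(v)^{-d}\,\tau(a_{-\log\ell(v)}q)\,d\mu(v).
$$
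By \eqref{renorm}, $e^{dt}\tau(a_tq)$ is nondecreasing in $t$. So there is $t_0$ such that $c\,\tau\circ a_{-t_0}\le\tau_f\le C\,\tau\circ a_{t_0}$. Thus $\tau_f$ is positive, finite, and not essentially bounded. With $b=i(\lambda,\sigma)$, Theorem \ref{flow} reads
\begin{equation}\label{equivalent}
\sum_{g\in\Gamma_T}f(g\lambda)\sim\kappa\,(T/b)^d\,\tau_f(a_{\log(T/b)}q).
\end{equation}
By ergodicity, almost every orbit visits any given set of positive measure at arbitrarily large times. Together with Section \ref{measures}, this proves the assertions on the lower and upper limits.

Replacing $f$ by $f(r\,\cdot)$ replaces $\tau_f$ by $r^{-d}\,\tau_f\circ a_{\log r}$. By \eqref{equivalent}, the ratio in the proposition is therefore equivalent to $r^{-d}\psi(a_{\log(T/b)}q)$, where $\psi=(\tau_f\circ a_{\log r})/\tau_f$.

Suppose that $\psi$ is almost everywhere constant. By Poincar\'e recurrence, the constant is $1$. Then $\tau_f$ is invariant under $a_{\log r}$, and it is constant because the flow is mixing. This is impossible. So $\psi$ is not constant, and by ergodicity it has no limit along almost every orbit. \qed

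\subsection{Integrability of $\tau$}

We prove Theorem \ref{integrable}. By \eqref{tauB} and homogeneity, it is enough to show that $B(\alpha+\alpha')$ is integrable for $\mu\otimes\mu$ on the quotient by $\Gamma$ of $\{\frac12\le i(\alpha,\alpha')\le1\}$.

A jointly filling pair in this set defines a quadratic differential \cite{GM}, hence a flat metric of area $i(\alpha,\alpha')\le1$. Write $|\eta|=i(\eta,\alpha+\alpha')$. The flat length of a closed curve $\eta$ lies between $|\eta|/\sqrt2$ and $|\eta|$.

By Bers' theorem and the collar lemma \cite{Bu}, the underlying Riemann surface has a pants decomposition $\{\beta_k\}$ whose curves are the cores of annuli $A_k$ of modulus at least $c$. After applying a mapping class, we may assume that this decomposition belongs to a fixed finite list, and that $0\le t_k(\alpha)<m_k(\alpha)$ for all $k$. Put
$$
e_k=m_k(\alpha)+m_k(\alpha')=|\beta_k|,\qquad
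\Delta_k=t_k(\alpha')m_k(\alpha)-t_k(\alpha)m_k(\alpha').
$$
The length--area inequality on $A_k$ gives $e_k\le C$. Then \eqref{det} gives $|\Delta_k|\le C$.

The next lemma is a length--area estimate of a familiar kind; compare \cite{Min,Ra}.

\begin{lem}\label{collar}
For every $\eta\in\ML$, we have $|\eta|\ge c\,m_k(\eta)\,e_k$.
\end{lem}

\begin{proof}
It is enough to show that an arc $I$ crossing $A_k$ has flat length at least $ce_k$. Indeed, the flat geodesic of a simple closed curve $\eta$ contains at least $m_k(\eta)$ non-overlapping such arcs, and weighted simple closed curves are dense in $\ML$.

Let $r$ be the flat length of $I$, and let $e$ be the flat length of the class $\beta_k$. We may assume that $r<e$. Fix $z\in I$. Every point of a flat ball of radius $s$ about $z$ is joined to $z$, or to a zero of the differential, by a straight segment of length at most $s$. The total cone angle at these points is bounded in terms of the genus. So the ball has area at most $Cs^2$.

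Multiply the flat metric by $1/\max(r,\operatorname{dist}(z,\cdot))$ on the ball of radius $e$ about $z$, and by $0$ outside it. The new area is at most $C(1+\log(e/r))$. Every core curve of $A_k$ meets $I$ and has flat length at least $e$. Its new length is therefore at least
$$
\int_0^{e-r}\frac{ds}{r+s}=\log(e/r).
$$
The length--area inequality on $A_k$ gives $\log^2(e/r)\le C(1+\log(e/r))$. Hence $r\ge ce$.
\end{proof}

Suppose that $|\eta|\le1$, and write $(m,t)=(m_k(\eta),t_k(\eta))$. By Lemma \ref{collar} and \eqref{det},
$$
m\le C/e_k,\qquad |t\,m_k(\alpha)-m\,t_k(\alpha)|\le C,\qquad |t\,m_k(\alpha')-m\,t_k(\alpha')|\le C .
$$
The last two conditions define a parallelogram of area at most $C/|\Delta_k|$. One of $m_k(\alpha)$ and $m_k(\alpha')$ is at least $e_k/2$. The corresponding condition, together with the first one, defines a region of area at most $C/e_k^2$. Consequently,
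$$
B(\alpha+\alpha')\le C\prod_{k=1}^d\frac1{\max(e_k^2,|\Delta_k|)}.
$$

We integrate this bound in Dehn--Thurston coordinates. Replacing the variable $t_k(\alpha')$ by $\Delta_k$ produces a factor $1/m_k(\alpha)$. This factor is cancelled by the integration over $0\le t_k(\alpha)<m_k(\alpha)$. The integral of $B(\alpha+\alpha')$ is thus at most
$$
C\left(\int_0^C\!\!\int_0^C\!\!\int_{-C}^C\frac{d\Delta\,dm\,dm'}{\max((m+m')^2,|\Delta|)}\right)^{d}.
$$
The inner integral is $O(1+|\log(m+m')|)$, so this quantity is finite. \qed

\subsection{Almost sure convergence of logarithmic averages}

We prove Theorem \ref{cesaro}. By Theorem \ref{integrable}, Birkhoff's theorem and Section \ref{measures}, almost every $\lambda$ satisfies the hypotheses of Theorem \ref{flow} and belongs to a pair $q=(\lambda,\lambda')$ such that
$$
\lim_{s\to\infty}\frac1s\int_0^s\tau(a_tq)\,dt=\int_{\Q}\tau\,d\mv .
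$$
Fix such a pair. Setting $t=\log T$, we obtain
$$
\lim_{R\to\infty}\frac1{\log R}\int_1^R\tau\big(a_{\log(T/u)}q\big)\,\frac{dT}T=\int_{\Q}\tau\,d\mv,
$$
uniformly for $u$ in compact subsets of $(0,\infty)$.

Integrate the formula of Theorem \ref{flow} against $dT/(T\log R)$ on $[1,R]$. The limit above, with $u=1$, shows that the contribution of the error term tends to zero. With $u=v\star\lambda$, it shows that the main term tends to
$$
\kappa\int_{\Q}\tau\,d\mv\int_{\ML}\frac{f(v)}{(v\star\lambda)^d}\,d\mu(v).
$$
This holds for every $f\in C_c(\ML\setminus\{0\})$. \qed

\end{document}
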